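\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc} \usepackage{mathptmx}
\newcommand{\del}[1]{\frac{\partial}{\partial #1}}
\newcommand{\indel}[1]{\partial/\partial #1}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ric}{\mathrm{Ric}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Quasihomogeneous structures with a dense automorphism orbit on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Gromov, a rigid geometric structure whose automorphism group has a dense orbit is locally homogeneous on a dense open set. Fisher conjectured that, for a $G$-structure on a compact manifold, this set is the whole manifold. We disprove the conjecture. There are real-analytic counterexamples among torsion-free affine connections in every dimension $n\geq 3$, which is optimal, and among pseudo-Riemannian conformal structures. The manifold may be simply connected, and the dense orbit may be that of a mixing flow or of a higher-rank lattice. In the presence of an ergodic finite volume, we prove local homogeneity when the generic isotropy is reductive.
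\end{abstract}

\maketitle

\section{Introduction}

This article is about the closed set that Gromov's open-dense orbit theorem leaves out. We show that this set need not be empty, even for classical real-analytic structures on compact manifolds. The main results are Theorem~\ref{thm-affine} (affine connections) and Theorem~\ref{thm-conformal} (conformal structures).

A geometric structure is \emph{locally homogeneous} if any point can be sent to any other by a local automorphism. Gromov~\cite[3.3.A]{Gro} proved that a rigid geometric structure of algebraic type whose automorphism group has a dense orbit is locally homogeneous on a dense open set. Whether this set can be proper is a question going back to D'Ambra and Gromov~\cite[7.3.C]{DaG}; see also~\cite[\S1]{Fra2}. It matters because a classification by means of $(G,X)$-structures needs local homogeneity at every point.

Some hypothesis on the structure is necessary: the projective line together with a parabolic vector field is rigid and has a dense orbit, but the zero of the vector field is a distinguished point. Fisher~\cite{Fis} proposed to consider $G$-structures, which have the same algebraic type at all points. We quote his conjecture in the form given in~\cite[\S1]{DG}.

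\medskip
\noindent\textbf{Conjecture} (Fisher). \emph{A rigid $G$-structure on a compact manifold whose automorphism group has a dense orbit is locally homogeneous.}
\medskip

The conclusion holds for contact Anosov flows with smooth stable and unstable distributions~\cite{BFL} and for Lorentz metrics in dimension three~\cite{Dum1,Fra2}; see also~\cite{DM,Mel}. Benveniste and Fisher~\cite{BF} showed that certain exotic actions obtained by blowing up preserve no rigid structure. Dumitrescu and Guillot~\cite{DG} classified the torsion-free analytic connections on compact oriented surfaces that are \emph{quasihomogeneous}, that is, locally homogeneous on a nonempty open set but not everywhere. They found that none of these has a dense automorphism orbit, so that the conjecture holds for such connections on surfaces. It fails in the next dimension.

\begin{theorem}\label{thm-affine}
For every $n\geq3$ there is a compact connected real-analytic $n$-manifold with a torsion-free real-analytic affine connection which is not locally homogeneous and whose automorphism group has an open dense orbit. For $n=3$ the manifold can be taken to be $S^1\times S^2$. For $n\leq 2$ there is no such connection.
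\end{theorem}

A torsion-free connection is a reduction of the bundle of second-order frames. The conjecture also fails for $G$-structures in the strictest sense, the reductions of finite type of the ordinary frame bundle.

\begin{theorem}\label{thm-conformal}
For every $k\geq1$ there is a compact connected manifold with a real-analytic conformal structure of signature $(2,2k+2)$ which is not locally homogeneous and whose conformal group has a dense orbit.
\end{theorem}

One might try to repair the conjecture by restricting the fundamental group, by asking for stronger dynamics, or by allowing a mild exceptional set. The next result gives obstacles to all three.

\begin{theorem}\label{thm-variants}
Each of the following is realized by a torsion-free real-analytic connection, which is not locally homogeneous, on a compact connected manifold~$M$.
\begin{enumerate}
\item\label{v-sc} The manifold is $S^2\times S^3$ and the automorphism group has an open dense orbit.
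\item\label{v-sing} The automorphism group has an open dense orbit, and an open subset of the zero set of the curvature is a locally trivial bundle, with nonsingular fiber, over an arbitrarily prescribed nonempty real algebraic subset of a projective space.
\item\label{v-mix} The manifold has dimension six and the connection is preserved by a topologically mixing flow.
\item\label{v-lat} For a prescribed $m\geq3$, the connection is preserved by an action of $\SL(m,\R)$ in which every lattice of $\SL(m,\R)$ has a dense orbit.
\end{enumerate}
\end{theorem}

By item~(\ref{v-sing}), every real-algebraic singularity occurs, up to a smooth factor, in an intrinsically defined subset of the complement of Gromov's open set. On surfaces, that complement is locally a point or a geodesic~\cite{DG}.

Our constructions all use expanding maps, and they give no volume-preserving counterexample. \emph{We do not settle the conjecture for unimodular structures, and in particular for pseudo-Riemannian metrics.} In that setting we prove the following partial result, which does not require compactness.

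\begin{theorem}\label{thm-volume}
Let $M$ be a connected real-analytic manifold. Consider a real-analytic structure on $M$ made of a torsion-free connection, a volume form of finite total volume and, possibly, finitely many tensor fields. Suppose that its automorphism group is ergodic. Suppose also that, at some point~$p$ where the Killing algebra is transitive, the isotropy algebra acts completely reducibly on $T_pM$. Then the structure is locally homogeneous.
\end{theorem}

Points where the Killing algebra is transitive exist by Gromov's theorem, so the only real restriction besides ergodicity is the one on the isotropy.

\begin{example}\label{example}
Here is the three-dimensional case of Theorem~\ref{thm-affine}, with a complete proof. In $\R^3$, let $\alpha=x\,dy-y\,dx$, and add to the standard connection the symmetric tensor
$$T=x\,(\alpha\otimes dx+dx\otimes\alpha)\otimes\del{z}.$$
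The resulting connection $\nabla$ is torsion-free, and its only nonzero Christoffel symbols are given by
\begin{equation}\label{eq-conn}
\nabla_{\del{x}}\del{x}=-2xy\del{z},\qquad \nabla_{\del{x}}\del{y}=\nabla_{\del{y}}\del{x}=x^2\del{z}.
\end{equation}
Let $G_0$ be the group of the linear maps
$$g_{a,b,c}(x,y,z)=(ax,\;by+cx,\;a^3bz),\qquad a,b\in\R^*,\ c\in\R.$$
The map $g_{a,b,c}$ multiplies $\alpha$ by $ab$ and $x\,dx$ by $a^2$. It therefore preserves $T$ and $\nabla$. Since $g_{a,b,c}(1,0,1)=(a,c,a^3b)$, the dense open set $\{xz\neq0\}$ is an orbit of~$G_0$.

The element $\gamma=g_{2,2,0}$, that is, $\gamma(x,y,z)=(2x,2y,16z)$, is central in $G_0$. Thus $\nabla$ and the action of $G_0$ descend to
$$M_0=(\R^3\setminus\{0\})/\langle\gamma\rangle\approx S^1\times S^2,$$
and the automorphism group of $(M_0,\nabla)$ has an open dense orbit. From~(\ref{eq-conn}),
$$R\left(\del{x},\del{y}\right)\del{x}=\left(\del{x}(x^2)+\del{y}(2xy)\right)\del{z}=4x\del{z},$$
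and, up to skew-symmetry, this is the only nonzero component of the curvature. The curvature vanishes exactly on the torus $\{x=0\}\subset M_0$, so $\nabla$ is not locally homogeneous. It is locally homogeneous on the complement of this torus, because translations in $z$ are local automorphisms.
\end{example}

The closest earlier construction is Frances's counterexample to the pseudo-Riemannian Lichnerowicz conjecture~\cite{Fra1}. We take from it the idea of dividing a polynomial structure by a weighted homothety. His examples are locally homogeneous. The difficulty here is to make the curvature degenerate while keeping, in the normalizer of the deck group, enough symmetries to have a dense orbit. The role of resonances for connections on Hopf manifolds is studied in~\cite{OV}.

Section~\ref{sec-background} collects the background. Section~\ref{sec-hopf} finishes the proof of Theorem~\ref{thm-affine} and proves items~(\ref{v-sc}) and~(\ref{v-sing}) of Theorem~\ref{thm-variants}. Theorem~\ref{thm-conformal} is proved in Section~\ref{sec-conformal}. There the dense orbit comes from $\SL(2,\Z)$, and the degeneration is detected by factoring the sectional curvature polynomial. Section~\ref{sec-dynamics} proves the remaining items of Theorem~\ref{thm-variants}, and Section~\ref{sec-volume} proves Theorem~\ref{thm-volume}.

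\section{Curvature, Killing fields and dense orbits}\label{sec-background}

We use the conventions $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Ric(Y,Z)=\mathrm{tr}(X\mapsto R(X,Y)Z)$. Most of our connections have the following form.

\begin{lemma}\label{lem-curv}
Let $D$ be a torsion-free connection, $s$ a $D$-parallel symmetric bilinear form and $X$ a vector field with $s(X,\cdot)=0$. The connection $\nabla=D+s\otimes X$ is torsion-free and has curvature
$$R(u,v)w=R^D(u,v)w+s(v,w)D_uX-s(u,w)D_vX.$$
\end{lemma}

\begin{proof}
For a symmetric tensor $T$, the curvature of $D+T$ is
$$R^D(u,v)w+(D_uT)(v,w)-(D_vT)(u,w)+T(u,T(v,w))-T(v,T(u,w)).$$
For $T=s\otimes X$ the last two terms vanish.
\end{proof}

A \emph{Killing field} of a structure is a local vector field whose flow preserves it. Suppose that the structure is analytic and includes a connection. Then every germ of Killing field extends along every path~\cite{Nom,Amo,Gro}, and the Lie algebra of these germs, the \emph{Killing algebra}, is the same at all points of a connected manifold. It is \emph{transitive} at $p$ if its values span $T_pM$. Those of its elements that vanish at $p$ form the \emph{isotropy algebra}. A local automorphism fixing $p$ is linear in exponential coordinates at~$p$.

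A group action on a manifold is \emph{topologically transitive} if, for any two nonempty open sets, some translate of the first meets the second. By Baire's theorem this is equivalent to the existence of a dense orbit. A flow $\varphi^t$ is \emph{topologically mixing} if $\varphi^t(O_1)$ meets $O_2$ for all large $t$, whenever $O_1$ and $O_2$ are nonempty open sets. We will use three classical facts.
\begin{enumerate}
\item[(a)] The $\SL(2,\Z)$-orbit of a vector of $\R^2$ lying on no rational line is dense in $\R^2$ (Hedlund~\cite{Hed}; see also~\cite{Dal}).
\item[(b)] If the limit set of a torsion-free Fuchsian group is the whole circle, the geodesic flow of the quotient surface is topologically mixing~\cite{Ebe}.
\item[(c)] The action of $\SL(m,\R)$ on its quotient by a lattice is mixing for the invariant probability measure (Howe--Moore; see~\cite[Ch.~2]{Zim}).
\end{enumerate}

\section{Connections built on Hopf manifolds}\label{sec-hopf}

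\subsection{Proof of Theorem~\ref{thm-affine}}
The case $n=3$ is Example~\ref{example}. For $n>3$, take the product of $(M_0,\nabla)$ with a flat torus of dimension $n-3$. The product of $G_0$ with the translations has an open dense orbit, and the curvature vanishes exactly where $x=0$.

Connections in dimension one are flat. Suppose that a torsion-free analytic connection on a compact surface has a dense automorphism orbit and is not locally homogeneous. The same is then true on the orientation cover, so we may suppose that the surface is oriented. By Gromov's theorem the connection is quasihomogeneous. Dumitrescu and Guillot show, as a consequence of their global classification~\cite[\S1]{DG}, that the automorphism group of such a connection is, up to a finite group, a flow with closed orbits. It has no dense orbit, a contradiction.\qed

\begin{remark}
The connection of Example~\ref{example} is Ricci-flat, so its curvature equals its projective Weyl tensor. The underlying projective structure is thus a counterexample too. Read in $\C^3$, the same formulae give a holomorphic counterexample on a Hopf threefold.
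\end{remark}

\subsection{A simply connected example}
We prove item~(\ref{v-sc}) of Theorem~\ref{thm-variants}. Twisting by a circle action to obtain simply connected examples is a familiar device; compare~\cite[\S5]{DA}.

The flow $g_{e^t,e^t,0}$ of $E=x\,\indel{x}+y\,\indel{y}+4z\,\indel{z}$ is central in $G_0$. It induces a free action of the circle $\R/(\log 2)\Z$ on $M_0$, and the unit sphere of $\R^3$ is a global section for this action. Let $\pi:M\to S^2$ be the bundle with fiber $M_0$ associated, through this action, to the Hopf fibration $S^3\to S^2$. Then
$$M=S^3\times_{S^1}M_0\approx S^3\times S^2 .$$
The group $\mathrm{SU}(2)\times G_0$ acts on $M$, and the image of $S^3\times\{xz\neq0\}$ is an open dense orbit. Each fiber of $\pi$ carries the connection $\nabla$ and the vector field~$E$.

The $\mathrm{SU}(2)$-invariant principal connection of the Hopf fibration lifts each vector field $X$ of $S^2$ to a vector field $X^h$ of $M$. In a local trivialization, $X^h=X-a(X)E$ for a one-form $a$ on the base. If $\sigma=da$, then $[X^h,Y^h]=[X,Y]^h-\sigma(X,Y)E$. Let $D$ be the Levi-Civita connection of the round sphere. For vertical vector fields $V$ and $W$, set
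\begin{gather*}
\nabla'_VW=\nabla_VW,\qquad \nabla'_VX^h=0,\qquad \nabla'_{X^h}V=[X^h,V],\\
\nabla'_{X^h}Y^h=(D_XY)^h-{\textstyle\frac12}\sigma(X,Y)E .
\end{gather*}
This defines a torsion-free analytic connection $\nabla'$ on $M$, invariant under $\mathrm{SU}(2)\times G_0$. For vertical $V$, $W$, $W'$, its curvature satisfies
\begin{gather*}
R'(V,W)W'=R(V,W)W',\qquad R'(V,W)X^h=0,\qquad R'(X^h,V)W=0,\\
R'(V,X^h)Y^h=-{\textstyle\frac12}\sigma(X,Y)\nabla_VE .
\end{gather*}
The third identity expresses that $E$ is a Killing field of $\nabla$. Moreover, both $R'(X^h,Y^h)V$ and $R'(X^h,Y^h)Z^h-(R^D(X,Y)Z)^h$ are vertical. Taking traces, and using that $\nabla$ is Ricci-flat, we get
$$\Ric'=\pi^*\Ric^D-{\textstyle\frac12}\,\mathrm{tr}(\nabla E)\,\pi^*\sigma .$$
The kernel of the symmetric part of $\Ric'$ is thus the vertical distribution, which is consequently preserved by every local automorphism of $\nabla'$. The restriction of $R'$ to this distribution vanishes exactly where $x=0$. Hence $\nabla'$ is not locally homogeneous.\qed

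\subsection{Prescribing the singularities}
We prove item~(\ref{v-sing}) of Theorem~\ref{thm-variants}. Let $Z$ be a nonempty real algebraic subset of $\R P^{m-1}$, with $m\geq2$. Let $V$ be the space of real $m\times m$ matrices, on which $g\in\mathrm{GL}(m,\R)$ acts by $v\mapsto vg^{-1}$. Let $C\subset V$ consist of zero and the matrices of rank one whose image belongs to $Z$. This is a proper invariant algebraic cone.

For $d$ large enough, $C$ is the common zero set of the space $I$ of all homogeneous polynomials of degree $d$ vanishing on it. Let $W$ be the dual of the span of the products of two elements of $I$, and let $P:V\to W$ be the evaluation map. It is homogeneous of degree $2d$, and $P(vg^{-1})=\rho(g)P(v)$ for the natural representation $\rho$ on $W$. We have
\begin{equation}\label{eq-crit}
dP_v=0\iff v\in C .
\end{equation}
Indeed, a product of two elements of $I$ vanishes to second order along $C$. Conversely, $dP_v=0$ implies $P(v)=0$ by Euler's relation, and then $f(v)^2=0$ for every $f\in I$.

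Use coordinates $(v,w,t,\theta)$ on $((V\oplus W\oplus\R)\setminus\{0\})\times S^1$. Let $D$ be the standard flat connection, let $X=(0,P(v),0,0)$ and let $\nabla=D+d\theta^2\otimes X$. The maps
$$(v,w,t,\theta)\mapsto(vg^{-1},\;\rho(g)w+tw_0,\;ct,\;\theta+\theta_0),$$
with $g\in\mathrm{GL}(m,\R)$, $w_0\in W$, $c\in\R^*$ and $\theta_0\in S^1$, preserve $D$, $d\theta$ and $X$. They form a group which is transitive on $\{t\det v\neq0\}$. The element
$$(v,w,t,\theta)\mapsto(2v,4^dw,4^dt,\theta)$$
is central in this group, and the quotient by it is a compact connected manifold $M$. The induced connection on $M$ has an open dense automorphism orbit.

By Lemma~\ref{lem-curv} and~(\ref{eq-crit}), the curvature vanishes exactly where $v\in C$. In particular, the connection is not locally homogeneous. On the part of this set where $v\neq0$, the map sending a point to the image of $v$ is a locally trivial fibration onto $Z$. Its fiber is the quotient of $(\R^m\setminus\{0\})\times W\times\R\times S^1$ by the above element, which is a manifold.\qed

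\section{Quasihomogeneous conformal structures}\label{sec-conformal}

This section proves Theorem~\ref{thm-conformal}. Our metric is obtained from the flat Patterson--Walker metric~\cite{PW} on the cotangent bundle of a two-torus by adding a Hermitian bundle with nonzero curvature.

\subsection{The manifold}
Use coordinates $(q,\xi,y)$ on $\R^2\times\R^2\times\C^k$ and write $y=y'+iy''$. Consider the constant two-forms
$$F=dq_1\wedge dq_2,\qquad \Omega=\sum_j dy_j'\wedge dy_j'',$$
and the one-forms $A(u)=\frac12F(q,u)$ and $J(u)=\Omega(y,u)$. Define
\begin{equation}\label{eq-metric}
g=2\,d\xi\cdot dq+|dy+iAy|^2=2\,d\xi\cdot dq+|dy|^2+2AJ+|y|^2A^2,
\end{equation}
where products of one-forms are symmetric products. The first expression shows that $g$ has signature $(2,2k+2)$. For $v\in\R^2$, $B\in\SL(2,\Z)$, $\lambda>0$ and $u\in\mathrm{U}(k)$, let
\begin{align*}
T_v(q,\xi,y)&=(q+v,\;\xi,\;e^{-iF(v,q)/2}y),\\
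\Phi_B(q,\xi,y)&=(Bq,\;{}^tB^{-1}\xi,\;y),\\
H_{\lambda,u}(q,\xi,y)&=(q,\;\lambda^2\xi,\;\lambda uy).
\end{align*}
Since $T_v^*A=A+\frac12F(v,dq)$, the map $T_v$ multiplies $dy+iAy$ by $e^{-iF(v,q)/2}$, and is an isometry. The map $\Phi_B$ is an isometry, and $H_{\lambda,u}$ multiplies $g$ by $\lambda^2$. The maps $H_{\lambda,u}$ commute with the $T_v$ and the $\Phi_B$, and $\Phi_BT_v\Phi_B^{-1}=T_{Bv}$. Finally, $T_vT_w$ is $T_{v+w}$ followed by the multiplication of $y$ by $e^{-iF(v,w)/2}$.

On the lattice $L=2\sqrt{\pi}\,\Z^2$ the form $F$ takes values in $4\pi\Z$. Hence $H_{2,1}$ and the $T_v$ with $v\in L$ generate a group isomorphic to $\Z^3$. It acts freely, properly and cocompactly on $\{(\xi,y)\neq(0,0)\}$. The quotient $N$ is a bundle over $\R^2/L$ with fiber $S^1\times S^{2k+1}$. It inherits an analytic conformal structure, preserved by all the $\Phi_B$ and all the $H_{\lambda,u}$.

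\subsection{The dense orbit}
On the dense open set $\{y\neq0\}$ of $N$, the map
$$(q,\xi,y)\mapsto(q,\xi/|y|^2)\in(\R^2/L)\times\R^2$$
is an open surjection. It is $\SL(2,\Z)$-equivariant, and its fibers are the orbits of the group of the $H_{\lambda,u}$. The conformal group of $N$ is therefore topologically transitive, by the following lemma.

\begin{lemma}
The action $B\cdot(q,\xi)=(Bq,{}^tB^{-1}\xi)$ of $\SL(2,\Z)$ on $(\R^2/L)\times\R^2$ is topologically transitive.
\end{lemma}

\begin{proof}
We may suppose that $L=\Z^2$. Let $O_1\times P_1$ and $O_2\times P_2$ be nonempty open sets, with $P_2$ bounded. Choose $\xi\in P_1$ on no rational line. By fact~(a) of Section~\ref{sec-background}, there is a sequence of distinct matrices $B_j\in\SL(2,\Z)$ with ${}^tB_j^{-1}\xi\in P_2$.

Let $m,m'\in\Z^2$ be nonzero. The matrices ${}^tB_j^{-1}$ for which ${}^tB_jm=m'$ are bounded on the basis $(m',\xi)$ of $\R^2$, so there are only finitely many of them. It follows that
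$$\int(f_2\circ B_j)f_1\to\int f_2\int f_1$$
when $f_1$ and $f_2$ are characters of the torus, and hence for all $f_1,f_2\in L^2$. Thus $B_jO_1$ meets $O_2$ for large $j$, and $B_j\cdot(O_1\times P_1)$ meets $O_2\times P_2$.
\end{proof}

\subsection{The Weyl tensor}
Let $K(u,v)=g(R(u,v)v,u)$.

\begin{lemma}\label{lem-K}
At a point with $q=0$,
$$K(u,v)=-3\,F(u,v)\,\Psi(u,v),\qquad\text{where }\Psi=\Omega+{\textstyle\frac14}|y|^2F .$$
The metric $g$ is Ricci-flat.
\end{lemma}

\begin{proof}
For constant vector fields $u$ and $v$,
\begin{multline*}
K(u,v)=\partial_u\partial_v\,g(u,v)-{\textstyle\frac12}\partial_u^2\,g(v,v)-{\textstyle\frac12}\partial_v^2\,g(u,u)\\
+g(\nabla_uv,\nabla_uv)-g(\nabla_uu,\nabla_vv).
\end{multline*}
By~(\ref{eq-metric}), the nonconstant part of $g(u,v)$ is $A(u)J(v)+A(v)J(u)+|y|^2A(u)A(v)$. We have $\partial_uA(v)=\frac12F(u,v)$ and $\partial_uJ(v)=\Omega(u,v)$, and $A$ vanishes where $q=0$. At such a point Koszul's formula gives
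$$2g(\nabla_uv,w)=F(u,w)J(v)+F(v,w)J(u).$$
So all the vectors $\nabla_uv$ lie in the totally isotropic plane spanned by $\indel{\xi_1}$ and $\indel{\xi_2}$, and the last two terms of $K$ vanish. With $f=F(u,v)$ and $o=\Omega(u,v)$,
$$\partial_u\partial_v\,g(u,v)=-fo-{\textstyle\frac14}|y|^2f^2,\qquad \partial_u^2\,g(v,v)=\partial_v^2\,g(u,u)=2fo+{\textstyle\frac12}|y|^2f^2 .$$
This gives the formula for $K$.

The trace of the quadratic form $u\mapsto K(u,v)$ is $\Ric(v,v)$. It equals $-3$ times the scalar product of the covectors $F(\cdot,v)$ and $\Psi(\cdot,v)$. The first is a combination of the $dq_i$, and the second of the $dq_i$, $dy_j'$ and $dy_j''$. They are orthogonal, so $\Ric=0$ where $q=0$. By the isometries $T_v$, $v\in\R^2$, the Ricci tensor vanishes everywhere.
\end{proof}

The curvature of $g$ thus equals its Weyl tensor. The differential of a local conformal map must therefore preserve the polynomial $K$, up to a nonzero factor.

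A bilinear form of rank at least two is an irreducible polynomial in $(u,v)$. Hence $F$ and $\Psi$ are the irreducible factors of $K$, and the unordered pair of their ranks is a local conformal invariant. By Lemma~\ref{lem-K}, and because the $T_v$ preserve $|y|$, this pair is $\{2,2k\}$ where $y=0$ and $\{2,2k+2\}$ elsewhere. Both kinds of points occur in $N$, which is thus not locally homogeneous. This finishes the proof of Theorem~\ref{thm-conformal}.\qed

\section{Flows and lattices}\label{sec-dynamics}

On a semisimple Lie group $S$, and on its quotients by lattices, we use the Levi-Civita connection of the Killing form $\kappa$. It is bi-invariant, and its curvature tensor, $-\frac14[[u,v],w]$ on invariant vector fields, is parallel.

\subsection{A mixing flow}
We prove item~(\ref{v-mix}) of Theorem~\ref{thm-variants}. The group $G_0$ of Example~\ref{example} has finitely many components, and so has a dense subgroup with finitely many generators, say~$r\geq2$. Let $\Gamma\subset S=\mathrm{PSL}(2,\R)$ be the fundamental group of a closed hyperbolic surface of genus $r$. It maps onto the free group of rank $r$, so there is a homomorphism $\rho:\Gamma\to G_0$ with dense image. Since $G_0$ is solvable, the kernel $\Gamma_0$ of $\rho$ is nontrivial. Being normal in $\Gamma$, it has the whole circle as its limit set.

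Let $M$ be the quotient of $S\times M_0$ by the action $\delta\cdot(h,p)=(\delta h,\rho(\delta)p)$ of $\Gamma$, with the product connection. The values of the curvature tensor span a space of dimension three where $x=0$, and four elsewhere. The connection is thus not locally homogeneous. It is preserved by right multiplication by the diagonal one-parameter subgroup $a_t$ of~$S$.

Let $O_1\times P_1$ and $O_2\times P_2$ be nonempty open subsets of $S\times M_0$. As $G_0$ has a dense orbit and $\rho(\Gamma)$ is dense in $G_0$, there is $\delta\in\Gamma$ such that $\rho(\delta)P_1$ meets $P_2$. By fact~(b), applied to $\Gamma_0\backslash S$, for every large $t$ there is $\delta_0\in\Gamma_0$ such that $\delta_0\delta O_1a_t$ meets $O_2$. Then $\delta_0\delta\cdot(O_1a_t\times P_1)$ meets $O_2\times P_2$. The flow is topologically mixing on $M$.\qed

\subsection{Higher-rank lattices}
We prove item~(\ref{v-lat}) of Theorem~\ref{thm-variants}. Let $S=\SL(m,\R)$, with $m\geq3$, and let $\Gamma\subset S$ be a cocompact lattice. Let $H$ be the quotient of $(\R^m\oplus\R^m)\setminus\{0\}$ by the homothety of ratio two, with its flat connection. The linear vector field $X(v_1,v_2)=(0,v_1)$ descends to $H$.

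On $M=S/\Gamma\times H$, let $D$ be the product connection, and let $\nabla=D+\kappa\otimes X$, where $\kappa$ is pulled back from the first factor. The diagonal action of $S$ preserves $\nabla$.

The tensor $DX$ is $D$-parallel and $D_XX=0$. By Lemma~\ref{lem-curv}, the curvature $R$ of $\nabla$ is $D$-parallel, and it vanishes whenever one of its arguments is $X$. Consequently
$$(\nabla_tR)(u,v)w=\kappa\bigl(t,R(u,v)w\bigr)X=\kappa\bigl(t,R^D(u,v)w\bigr)X .$$
This tensor vanishes exactly where $v_1=0$, so $\nabla$ is not locally homogeneous.

Since $m\geq3$, the pairs of independent vectors form a single $S$-orbit $S/Q$, dense in $\R^m\oplus\R^m$, and $Q$ is closed and noncompact. Let $\Lambda\subset S$ be any lattice. By fact~(c), the action of $S$ on $S/\Lambda\times S/\Gamma$ is mixing, so that of $Q$ is ergodic and has a dense orbit. Equivalently, $S$ has a dense orbit in $S/\Lambda\times S/\Gamma\times S/Q$. Equivalently again, $\Lambda$ has a dense orbit in $S/\Gamma\times S/Q$. It thus has one in $M$.\qed

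\section{Structures with an ergodic volume}\label{sec-volume}

We prove Theorem~\ref{thm-volume}. Let $n=\dim M$ and let $\omega$ be the volume form, normalized to have total volume one. Let $\Lambda$ be the automorphism group, and let $U$ be the set where the Killing algebra is transitive. It is nonempty by hypothesis. Being the complement of an analytic set, it is open, dense and of full measure. By ergodicity, $\Lambda$ permutes the components of $U$ transitively. Hence any two points of $U$ are related by a local automorphism, and we must show that $U=M$.

Let $\mathfrak{g}$ be the Killing algebra at $p$ and $\mathfrak{h}$ the isotropy algebra. Let $H$ be the group of germs of automorphisms fixing $p$. In exponential coordinates, $H$ is the subgroup of $\mathrm{GL}(T_pM)$ fixing the Taylor series of the structure. It is thus an algebraic group, with Lie algebra $\mathfrak{h}$, and it is reductive by hypothesis.

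The map $Y\mapsto(Y(p),(\nabla Y)_p)$ embeds $\mathfrak{g}$ equivariantly in $T_pM\oplus\mathrm{End}(T_pM)$. The representation of $H$ on $\mathfrak{g}$ is therefore algebraic, and so completely reducible. It is faithful, because $T_pM$ is a quotient of it. The trace form of a faithful algebraic representation of a reductive group is nondegenerate (the group is self-adjoint for some scalar product~\cite{Mos}). Thus \emph{the Killing form of $\mathfrak{g}$ is nondegenerate on $\mathfrak{h}$}.

\begin{lemma}
The Lie algebra $\mathfrak{g}$ is unimodular.
\end{lemma}

\begin{proof}
Suppose that the $H$-invariant linear form $\tau=\mathrm{tr}\circ\mathrm{ad}$ is nonzero. By complete reducibility, some $\zeta\in\mathfrak{g}$ fixed by $H$ has $\tau(\zeta)=1$. As $H$ fixes $\zeta(p)$, there is a unique vector field $X$ on $U$ which is invariant under all local automorphisms and satisfies $X(p)=\zeta(p)$. It is analytic, commutes with the Killing fields, and has constant divergence.

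To compute this divergence, take $Y_1,\ldots,Y_n\in\mathfrak{g}$ independent at $p$. At the point $p$,
\begin{align*}
(\mathrm{div}X)\,\omega(Y_1,\ldots,Y_n)&=X\cdot\omega(Y_1,\ldots,Y_n)=\zeta\cdot\omega(Y_1,\ldots,Y_n)\\
&=\sum_i\omega(Y_1,\ldots,[\zeta,Y_i],\ldots,Y_n).
\end{align*}
The endomorphism $\mathrm{ad}\,\zeta$ vanishes on $\mathfrak{h}$, so its trace on $\mathfrak{g}/\mathfrak{h}=T_pM$ is $\tau(\zeta)$. Thus $\mathrm{div}X=1$.

Take $f\in C_c^\infty(U)$ with $\int f\omega=1$. Then $\int(Xf)\omega=-1$. Consider the closed convex hull of the $\Lambda$-orbit of $(f,Xf)$ in $L^2\oplus L^2$. Its element of least norm is invariant. By ergodicity it is a pair of constants, necessarily $(1,-1)$. Since $X$ is $\Lambda$-invariant, there are convex combinations $f_j\in C_c^\infty(U)$ of translates of $f$ with $f_j\to1$ and $Xf_j\to-1$ in $L^2$. Integration by parts gives
$$\int(Xf_j)f\,\omega=-\int f_j\,(Xf+f)\,\omega .$$
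The left-hand side tends to $-1$ and the right-hand side to $0$, a contradiction.
\end{proof}

The rest of the argument extends one that Dumitrescu used in the case of trivial isotropy~\cite[Lemme~3.2]{Dum1}. Let $O\subset M$ be any connected and simply connected open set, and identify $\mathfrak{g}$ with the algebra of Killing fields on $O$. For $x\in O$, define $\Delta(x)\in\bigwedge^n\mathfrak{g}^*$ by
$$\Delta(x)(Y_1,\ldots,Y_n)=\omega_x(Y_1(x),\ldots,Y_n(x)).$$
It is nonzero exactly when $x\in U$. The derivative of $\Delta$ along $Y\in\mathfrak{g}$ is, up to sign, the coadjoint action of $Y$ on $\Delta$.

Let $k=\dim\mathfrak{h}$. Since $\mathfrak{g}$ is unimodular, $\bigwedge^n\mathfrak{g}^*$ and $\bigwedge^k\mathfrak{g}$ are isomorphic $\mathfrak{g}$-modules. For $x\in U\cap O$, the element $\Delta(x)$ corresponds to the exterior product of a basis of the isotropy algebra at $x$. The Gram determinant of the Killing form defines an invariant quadratic form $\beta$ on $\bigwedge^k\mathfrak{g}$; if $k=0$, we let $\beta$ be the square.

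The analytic function $\beta\circ\Delta$ is annihilated by every Killing field. It is thus locally constant on $U\cap O$, and hence constant on $O$. It is nonzero on $U\cap O$, because the Killing form is nondegenerate on the isotropy algebra there. So $\Delta$ does not vanish on $O$, and $O\subset U$. This proves that $U=M$, and Theorem~\ref{thm-volume}.\qed

\end{document}
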